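\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Regularity for $p$-harmonic maps and flows into CAT(0) spaces]
{Lipschitz regularity for $p$-harmonic maps into CAT(0) spaces
and for their heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider maps from a Riemannian manifold into a complete CAT(0) space
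which minimize the $p$-energy, or more generally an energy of Orlicz type,
or which evolve by its gradient flow. For every $1<p<\infty$ we prove that
minimizers are locally Lipschitz and that the flow makes bounded data locally
Lipschitz at every positive time. This extends the theorem of Korevaar and
Schoen, and its recent parabolic counterpart, from $p=2$ to all exponents.
The constants depend on the domain only through its dimension and a lower
Ricci bound.

The main step is a metric version of the weighted energy estimate of Diening,
Scharle and Schwarzacher for parabolic systems of Uhlenbeck type.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the interior regularity of $p$-harmonic maps and
of their heat flow when the target is a metric space of non-positive
curvature. The \emph{$p$-energy} of a map $u$ between Riemannian manifolds is
\begin{equation}\label{eq:penergy}
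  \frac1p\int_\Omega|\nabla u|^p\,dx,\qquad 1<p<\infty,
\end{equation}
where $|\nabla u|^2$ is the trace of the pull-back metric. It is the case
$\phi(s)=s^p/p$ of the \emph{$\phi$-energy}
\begin{equation}\label{eq:energy}
  E(u)=\int_\Omega\phi(|\nabla u|)\,dx,
\end{equation}
where $\phi$ is an Orlicz function as in Assumption~\ref{ass:phi}. For the
target $\R^N$ the gradient flow of $E$ is the parabolic Uhlenbeck system
\begin{equation}\label{eq:system}
  \partial_tu-\operatorname{div}\Big(\frac{\phi'(|\nabla u|)}{|\nabla u|}
  \nabla u\Big)=0 .
\end{equation}
Korevaar and Schoen~\cite{KS} found that the pull-back metric also exists for
Sobolev maps into a complete CAT(0) space $X$, for instance a tree or a
Euclidean building. Then $E$ is a convex functional on $L^2(\Omega;X)$. We
call its local minimizers \emph{$\phi$-harmonic}, and the trajectories of its
gradient flow \emph{$\phi$-caloric}. The question is whether these maps arelocally Lipschitz. Theorems~\ref{thm:flow} and~\ref{thm:harmonic} show that
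they are.

For $p=2$ this is well understood. Gromov and Schoen~\cite{GS} proved that
harmonic maps into non-positively curved complexes are locally Lipschitz, and
Korevaar and Schoen~\cite{KS} did so for all CAT(0) targets. Bochner
inequalities and estimates in terms of the Ricci curvature were obtained
in~\cite{Fre,ZZZ}, and singular domains were treated in~\cite{ZZ18,MS,Gig}.
The heat flow was constructed by Mayer~\cite{May} and Jost~\cite{Jos}. Its
Lipschitz regularity was established only recently, by Lin, Segatti, Sire and
Wang~\cite{LSSW} and by Zhang and Zhu~\cite{ZZ26}.

For $p\neq2$ and the target $\R^N$, gradient bounds go back to
Uhlenbeck~\cite{Uhl} and to DiBenedetto and Friedman~\cite{DF}. Diening,
Scharle and Schwarzacher~\cite{DSS} proved them for~\eqref{eq:system}. For
smooth curved targets we refer to~\cite{HL,FR}. All these proofs
differentiate the equation. For CAT(0) targets the closest result we know is
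due to Guo and Xiang~\cite{GX}, who proved H\"older continuity when $p$ equals
the dimension of the domain. To our knowledge Lipschitz continuity was open
for every $p\neq2$, for minimizers as well as for the flow.

The argument of~\cite{KS} compares $u$ with a translate and shows that their
squared distance is subharmonic. For $p\ne2$ this comparison does not give a
closed inequality for the distance. We use instead the key idea
of~\cite{DSS}. The difference quotients in all directions are tested together,
with a common monotone weight $f$ of their total length. The terms containing
$f'$ add up to a non-negative quantity in the limit. One may then take for $f$
an indicator function and run a De Giorgi iteration on $|\nabla u|$.

In~\cite{DSS} the sign of the $f'$-terms is computed from $\nabla^2u$, which
has no meaning here. We replace it by two facts. First, the interpolation of
two maps along geodesics is controlled by two explicit vectors in $\R^{n+1}$,
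to which the Euclidean monotonicity inequalities apply
(Lemma~\ref{lem:model}). Second, the $f'$-terms split into a square and a
product of a weakly and a strongly convergent factor, and the limit of the
latter is given by the pull-back metric (Lemmas~\ref{lem:angle}
and~\ref{lem:sign}). Only the scalar function $|\nabla u|$ is differentiated.

\section{Notations and main results}

Throughout, $M$ is a complete smooth Riemannian manifold of dimension
$n\geq2$ with $\Ric\geq-K$ for some $K\geq0$, and $\Omega\subset M$ is open.
For a ball $B$ we write $\sigma B$ for the concentric ball with $\sigma$ times
the radius. Suprema are essential suprema. We use the growth condition
of~\cite{DSS}.

\begin{assumption}\label{ass:phi}
The function $\phi\in C^1([0,\infty))\cap C^2((0,\infty))$ satisfies
$\phi(0)=\phi'(0)=0$, and there is $\Lambda\geq1$ such that
\[
  0<\Lambda^{-1}\phi'(s)\leq s\,\phi''(s)\leq\Lambda\,\phi'(s)
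  \qquad\text{for all }s>0.
\]
\end{assumption}

The letter $c$ and the constants hidden in $\lesssim$, $\gtrsim$ and $\eqsim$
depend only on $n$ and $\Lambda$, unless we say otherwise.

The target $(X,d)$ is a complete CAT(0) space, not necessarily locally
compact. We take it to be separable, with a dense sequence $(y_j)$. This is no
restriction, since measurable maps are essentially separably valued and the
closed convex hull of a separable set is separable.

Let $N$ be a manifold. A measurable map $u$ belongs to $W^{1,1}_\loc(N;X)$ if
the functions $d(u,y)$, $y\in X$, lie in $W^{1,1}_\loc(N)$ and their gradients
have a common majorant in $L^1_\loc$. For a tangent vector $\xi$ we put
\[
  |\partial_\xi u|:=\sup_j|\partial_\xi d(u,y_j)|.
\]
The following description is standard, see~\cite{Amb,KS,Res97}. If $\xi$ is a
smooth vector field without zeros, then a representative of $u$ is absolutely
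continuous on almost every flow line, with metric speed $|\partial_\xi u|$.
Moreover, $|\partial_\xi u|^2=\pi(\xi,\xi)$ for a symmetric bilinear form
$\pi\geq0$, the \emph{pull-back metric} (see Lemma~\ref{lem:calculus}). On $M$
we set $|\nabla u|^2:=\operatorname{tr}\pi$, which defines~\eqref{eq:energy}.

A map $u\in W^{1,1}_\loc(\Omega;X)$ is \emph{$\phi$-harmonic} if its energy is
locally finite and cannot be lowered by changing $u$ on a compact subset of
$\Omega$.

For the flow we assume that $\Omega$ is bounded; $\Omega=M$ is allowed if $M$
is compact. Let $d_2$ be the distance of the CAT(0) space $L^2(\Omega;X)$. Let
$\KK$ be either the set of all $w\in L^2(\Omega;X)$ with $E(w)<\infty$, or the
set of those with $d(w,\psi)\in W^{1,\phi}_0(\Omega)$ for one fixed such map
$\psi$ (the Dirichlet case). We put $E=\infty$ outside $\KK$. Then $E$ is
convex, lower semicontinuous and densely defined, see Remark~\ref{rem:convex}.
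Let $J_\sigma w$ be the minimizer of $E+d_2^2(\cdot,w)/(2\sigma)$.
By~\cite{May,Jos}, see also~\cite[Chapter~5]{Bac}, the limit
$u(t)=\lim_{m\to\infty}J_{t/m}^mu_0$ exists for every $u_0\in L^2(\Omega;X)$,
and $u_0\mapsto u(t)$ is $1$-Lipschitz. The curve $u$ is continuous on
$[0,\infty)$ and locally Lipschitz on $(0,\infty)$. The energy $E(u(t))$ is
non-increasing, and
\begin{equation}\label{eq:evi}
  \tfrac12d_2^2(u(t),w)-\tfrac12d_2^2(u(s),w)
  \leq\int_s^t\big(E(w)-E(u(r))\big)\,dr
\end{equation}
for $0\leq s<t$ and $w\in\KK$. We call $u$ the \emph{$\phi$-caloric map} with
initial value $u_0$.

The main result reads as follows.

\begin{theorem}\label{thm:flow}
Let $\phi$ satisfy Assumption~\ref{ass:phi} and let $u$ be $\phi$-caloric. Let
$t>0$, and let $B$ be a ball of radius $R$ with $2B\Subset\Omega$ and
$KR^2\leq1$.
\begin{enumerate}
\item[(a)] If $u_0$, and in the Dirichlet case also $\psi$, take values in one
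closed ball of radius $L$, then
\[
  \sup_B\phi(|\nabla u(t)|)\leq c\,\Big(\phi\Big(\frac LR\Big)
  +\frac{L^2}{t}\Big).
\]
\item[(b)] If $\phi(s)/s^p$ is non-decreasing for some $p>\frac{2n}{n+2}$,
then for every $u_0\in L^2(\Omega;X)$ the number
$\lambda=\sup_B|\nabla u(t)|$ is finite, and
\[
  \phi(\lambda)\,\min\Big\{1,\frac{t\,\phi(\lambda)}{R^2\lambda^2}\Big\}^{n/2}
  \leq\frac{c}{|B|}\inf_{w\in\KK}\Big(E(w)+\frac{d_2^2(u_0,w)}{t}\Big).
\]
Here $c$ also depends on $p$.
\end{enumerate}
In both cases $u$ is, locally in $(0,\infty)\times\Omega$, Lipschitz in space
and $\frac12$-H\"older in time.
\end{theorem}

Minimizers need no additional hypothesis.

\begin{theorem}\label{thm:harmonic}
Let $\phi$ satisfy Assumption~\ref{ass:phi}. Then every $\phi$-harmonic map
$u\colon\Omega\to X$ is locally Lipschitz. If $B$ is a ball of radius $R$ with
$4B\Subset\Omega$ and $KR^2\leq1$, and $y\in X$, then
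\[
  \sup_B\phi(|\nabla u|)\lesssim\fint_{2B}\phi(|\nabla u|)\,dx
  \lesssim\fint_{4B}\phi\Big(\frac{d(u,y)}R\Big)dx.
\]
\end{theorem}

Both theorems are proved in Section~\ref{sec:bounds}. We spell out the case of
the $p$-energy. The second sentence of (a) follows by letting $R\to\infty$. For
$p=2$ it is the Liouville theorem of Cheng~\cite{Che}, which was extended to
singular targets in~\cite{ZZZ}.

\begin{corollary}
Let $1<p<\infty$.
\begin{enumerate}
\item[(a)] Local minimizers of~\eqref{eq:penergy} with values in a complete
CAT(0) space are locally Lipschitz. If $\Ric\geq0$, then those defined on all
of $M$ and of sublinear growth are constant.
\item[(b)] In the situation of Theorem~\ref{thm:flow}(a), the gradient flow
of~\eqref{eq:penergy} satisfies
$\sup_B|\nabla u(t)|\leq c(n,p)\big(L/R+(L^2/t)^{1/p}\big)$.
\end{enumerate}
\end{corollary}

\begin{remark}
A restriction as in Theorem~\ref{thm:flow} is already present for $X=\R$. For
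$p<\frac{2n}{n+2}$ weak solutions of the $p$-Laplace heat equation need not be
locally bounded, see~\cite{DiB}.
\end{remark}

\begin{remark}
Korevaar and Schoen also consider the density
$\fint_{S^{n-1}}|\partial_\xi u|^p\,d\xi$. It is a multiple of $|\nabla u|^p$
if $p=2$ or if $\pi$ has rank at most one, as for maps into trees. In general
it defines a different functional, which lacks Uhlenbeck structure even for
$X=\R^N$. We make no claim about that functional.
\end{remark}

\section{First variation}

We write $(1-\theta)p+\theta q$ for the point on the geodesic from $p$ to $q$
at distance $\theta\,d(p,q)$ from $p$. Besides the convexity of the distance we
use three properties of CAT(0) spaces, see~\cite{Bac,KS,Res68}. The first two
are
\begin{gather}
  d^2(z,(1-\theta)p+\theta q)\leq(1-\theta)d^2(z,p)+\theta d^2(z,q)
  -\theta(1-\theta)d^2(p,q),\label{eq:cat}\\
  \big|d^2(p,q')+d^2(p',q)-d^2(p,q)-d^2(p',q')\big|\leq2\,d(p,p')\,d(q,q').
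  \label{eq:quad}
\end{gather}
The third is Reshetnyak's majorization theorem. For every geodesic
quadrilateral in $X$ there is a convex, possibly degenerate, quadrilateral in
the plane and a $1$-Lipschitz map from it into $X$ which maps each side
isometrically onto the corresponding geodesic.

Part (a) of the next lemma is due to Korevaar and Schoen~\cite{KS}.

\begin{lemma}\label{lem:calculus}
Let $u\in W^{1,1}_\loc(N;X)$. For almost every $x$ the following holds.
\begin{enumerate}
\item[(a)] The function $\xi\mapsto|\partial_\xi u|^2$ is a quadratic form on
$T_xN$.
\item[(b)] There are covectors $\ell^u_x(y)$, $y\in X$, such that
$\ell_x^u(u(x))=0$ and
\[
  |\ell^u_x(y)\xi-\ell^u_x(y')\xi|\leq d(y,y')\,|\partial_\xi u|.
\]
\end{enumerate}
If $\xi$ is a smooth vector field without zeros, then at almost every point
$x$ of almost every flow line all functions $-\frac12d^2(u,y)$, $y\in X$, are
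differentiable along the line, with derivative $\ell_x^u(y)\xi$.
\end{lemma}

\begin{proof}
In a chart, $d(u(x),u(x+h\xi))/h\to|\partial_\xi u|$ in $L^1_\loc$ as
$h\searrow0$. Apply~\eqref{eq:quad} to the values of $u$ at $x$, $x+h\xi$,
$x+h\zeta$ and $x+h\xi+h\zeta$. In the limit,
\[
  |\partial_{\xi+\zeta}u|^2+|\partial_{\xi-\zeta}u|^2
  \leq2|\partial_\xi u|^2+2|\partial_\zeta u|^2.
\]
Almost everywhere this holds for all rational $\xi,\zeta$, hence for all.
Replacing $(\xi,\zeta)$ by $(\xi+\zeta,\xi-\zeta)$ gives the opposite
inequality, and (a) follows.

Put $\ell_x^u(y_j)\xi:=-d(u,y_j)\,\partial_\xi d(u,y_j)$. By~\eqref{eq:quad}
the function $\frac12d^2(\cdot,y)-\frac12d^2(\cdot,y')$ is
$d(y,y')$-Lipschitz. This gives the inequality in (b) for the points $y_j$,
and we extend $\ell^u_x$ by continuity. Letting $y_j\to u(x)$ gives
$\ell^u_x(u(x))=0$. For the same reason, at a point of a flow line where the
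metric speed exists, the difference quotients of $d^2(u,y)$ are uniformly
Lipschitz in $y$. So their convergence for all $y_j$ implies it for all $y$.
\end{proof}

Now let $u,w\in W^{1,1}_\loc(N;X)$ and $d=d(u,w)$. Define the covectors
\[
  \alpha:=\ell^u_x(w(x))/d,\qquad\beta:=-\ell^w_x(u(x))/d,
\]
with $\alpha=\beta=0$ where $d=0$. By Lemma~\ref{lem:calculus} the functions
\[
  \alpha^\perp(\xi):=\big(|\partial_\xi u|^2-\alpha(\xi)^2\big)^{1/2},\qquad
  \beta^\perp(\xi):=\big(|\partial_\xi w|^2-\beta(\xi)^2\big)^{1/2}
\]
are seminorms. For an $n$-tuple $Z=(Z_1,\dots,Z_n)$ of tangent vectors let
$|\partial_Zu|^2:=\sum_i|\partial_{Z_i}u|^2$, and define two vectors in
$\R^{n+1}$ by
\begin{align*}
  U(Z)&:=\Big(\alpha(Z_1),\dots,\alpha(Z_n),
  \big(\textstyle\sum_i\alpha^\perp(Z_i)^2\big)^{1/2}\Big),\\
  W(Z)&:=\Big(\beta(Z_1),\dots,\beta(Z_n),
  \big(\textstyle\sum_i\beta^\perp(Z_i)^2\big)^{1/2}\Big).
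\end{align*}
Then
\begin{equation}\label{eq:lipZ}
  |U(Z)|=|\partial_Zu|,\qquad|U(Z)-U(\tilde Z)|\leq|\partial_{Z-\tilde Z}u|,
\end{equation}
and likewise for $W$ and $w$. We identify $\R^n$ with $\R^n\times\{0\}$ and
write $P'$ for the first $n$ components of $P\in\R^{n+1}$. Exchanging $u$ and
$w$ exchanges $U$ and $W$ and changes the sign of their first $n$ components.

The following lemma refines the interpolation inequality of~\cite{KS}. It
estimates one interpolated map on its own, rather than the sum of two.

\begin{lemma}\label{lem:model}
Let $\tau\in W^{1,1}_\loc(N)$ with $0\leq\tau\leq1$, and suppose that $d$
times the gradient of $\tau$ is locally integrable. Then
$u_\tau:=(1-\tau)u+\tau w$ lies in $W^{1,1}_\loc(N;X)$. Almost everywhere we
have, for all $\xi$ and $Z$,
\begin{gather}
  \partial_\xi d=\beta(\xi)-\alpha(\xi),\label{eq:dd}\\
  |\partial_Zu_\tau|\leq\big|(1-\tau)U(Z)+\tau W(Z)+d\,\partial_Z\tau\big|.
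  \label{eq:model}
\end{gather}
\end{lemma}

\begin{proof}
Work in a chart, on a line with a rational direction $\xi$ on which $u$, $w$
and $\tau$ are absolutely continuous. Denote their values by $p_s$, $q_s$,
$\tau_s$, and those of $u_\tau$ by $z_s$. By convexity of the distance,
\[
  d(z_0,z_s)\leq(1-\tau_s)d(p_0,p_s)+\tau_sd(q_0,q_s)
  +|\tau_s-\tau_0|\,d(p_0,q_0).
\]
Hence $u_\tau\in W^{1,1}_\loc$. We claim that almost everywhere~\eqref{eq:dd}
holds and
\begin{equation}\label{eq:plane}
  |\partial_\xi u_\tau|^2\leq
  \big((1-\tau)\alpha(\xi)+\tau\beta(\xi)+d\,\partial_\xi\tau\big)^2
  +\big((1-\tau)\alpha^\perp(\xi)+\tau\beta^\perp(\xi)\big)^2.
\end{equation}
On $\{d=0\}$ we have $\partial_\xi d=0$ almost everywhere,
and~\eqref{eq:plane} follows from the preceding inequality.

Let $s=0$ be a point with $d>0$ at which the metric speeds, the derivative of
$\tau$ and the derivatives from Lemma~\ref{lem:calculus} exist. Then
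\[
  d(p_s,q_0)=d-s\alpha(\xi)+o(s),\qquad d(p_0,q_s)=d+s\beta(\xi)+o(s).
\]
By~\eqref{eq:quad}, $d^2(p_s,q_s)=d^2(p_s,q_0)+d^2(p_0,q_s)-d^2+O(s^2)$. This
proves~\eqref{eq:dd}.

For $s>0$ majorize $p_0q_0q_sp_s$ by a quadrilateral
$\bar p_0\bar q_0\bar q_s\bar p_s$ in the closed upper half plane with
$\bar p_0=0$ and $\bar q_0=(d,0)$. Along a sequence $s\to0$ we have
$\bar p_s/s\to\bar a$ and $(\bar q_s-\bar q_0)/s\to\bar b$, where
$|\bar a|=|\partial_\xi u|$ and $|\bar b|=|\partial_\xi w|$. The diagonals in
the plane are at least as long as those in $X$, so $\bar a_1\leq\alpha(\xi)$
and $\bar b_1\geq\beta(\xi)$. On the other hand
$|\bar q_s-\bar p_s|=d(p_s,q_s)$, so
$\bar b_1-\bar a_1=\beta(\xi)-\alpha(\xi)$. Therefore both inequalities are
equalities, and
\[
  \bar a=(\alpha(\xi),\alpha^\perp(\xi)),\qquad
  \bar b=(\beta(\xi),\beta^\perp(\xi)).
\]
Now $d(z_0,z_s)\leq|(1-\tau_s)\bar p_s+\tau_s\bar q_s-\tau_0\bar q_0|$
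yields~\eqref{eq:plane}.

By continuity the claim extends to all $\xi$. Summing~\eqref{eq:plane} over
$\xi=Z_i$ and using Minkowski's inequality for the last term, we
obtain~\eqref{eq:model}.
\end{proof}

\begin{remark}\label{rem:convex}
We can now check the properties of $E$ used to define the flow. Convexity
follows from~\eqref{eq:model} with constant $\tau$, and the Dirichlet class is
convex because $d$ is. Let $w_m\to w$ in $L^2$ with bounded energy, and let
$(e_i)$ be a local orthonormal frame. Any weak limit of
$|\partial_{e_i}w_m|$ dominates every $|\partial_{e_i}d(w,y_j)|$, and hence
$|\partial_{e_i}w|$. Since $W^{1,\phi}_0$ is weakly closed, this gives lower
semicontinuity.

Finally, a simple map can be approximated in $L^2$ by Lipschitz maps, by
joining its values to one base point with cut-off functions of disjoint
supports. So Lipschitz maps are dense in $L^2(\Omega;X)$, and the same holds
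with a closed ball in place of $X$. Interpolating with $\psi$ near
$\partial\Omega$ shows that $\KK$ is dense as well.
\end{remark}

Translations of $\R^n$ will be replaced by the horizontal flows of the
orthonormal frame bundle $\pr\colon\OO\to M$. Its points are
$z=(x,e_1,\dots,e_n)$. It carries the usual $O(n)$-invariant metric and the
product of $dx$ with the Haar probability measure of the fibres. The flow
$\Phi^k_h$ moves $x$ to $\exp_x(he_k)$ and transports the frame in parallel.
It preserves the measure, and we denote its generator by $H_k$. We identify
maps on $M$ with their lifts. For functions on $\OO$ we write
$\nabla=\partial_H$ with $H=(H_1,\dots,H_n)$, and $D$ for the full derivative.

\emph{From now on a $\phi$-harmonic map is regarded as constant in time. For
such a map all $L^2$-conditions, and all terms that come from time differences
or time derivatives, are to be omitted.}

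\begin{lemma}\label{lem:variation}
Let $u$ be $\phi$-caloric or $\phi$-harmonic, $t>0$ and
$\Omega'\Subset\Omega$. On $\pr^{-1}(\Omega')$ let $w$ be a Sobolev map and
$\tau\geq0$ a bounded Sobolev function with compact support. Put
$d=d(u(t),w)$, and assume that $d\in L^2\cap L^\phi$ and
$|Dw|,\,d|D\tau|\in L^\phi$. Then
\begin{multline}\label{eq:variation}
  \limsup_{s\searrow0}\frac1{2s}\int\tau\big(d^2(u(t),w)-d^2(u(t-s),w)\big)\\
  \leq\int A(U)\cdot\big(\tau(W-U)+d\,\nabla\tau\big).
\end{multline}
Here $A(P):=\phi'(|P|)P/|P|$, and $U=U(H)$, $W=W(H)$ belong to the pair
$(u(t),w)$.
\end{lemma}

\begin{proof}
Suppose first that $w$ and $\tau$ are defined on $\Omega'$. For small
$\varepsilon>0$ the map
$w_\varepsilon=(1-\varepsilon\tau)u(t)+\varepsilon\tau w$ is an admissible
competitor. By~\eqref{eq:model} and dominated convergence,
$\limsup_{\varepsilon\to0}(E(w_\varepsilon)-E(u(t)))/\varepsilon$ is at most
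the right hand side of~\eqref{eq:variation}. For a $\phi$-harmonic map, with
the energies taken over $\Omega'$, this proves the claim. For the flow,
\eqref{eq:cat} gives, with $z=u(t-s)$,
\[
  d^2(z,w_\varepsilon)-d^2(u(t),w_\varepsilon)
  \leq d^2(z,u(t))+\varepsilon\tau\big(d^2(z,w)-d^2(u(t),w)\big).
\]
With~\eqref{eq:evi} and the monotonicity of the energy it follows that
\[
  \frac\varepsilon{2s}\int\tau\big(d^2(u(t),w)-d^2(z,w)\big)
  \leq E(w_\varepsilon)-E(u(t))+\frac{d_2^2(z,u(t))}{2s}.
\]
The last term is $O(s)$. We let $s\to0$, divide by $\varepsilon$ and let
$\varepsilon\to0$.

In the general case fix $\delta>0$. Cover $\pr(\supp\tau)$ by finitely many
small balls that carry smooth sections $\sigma_j$ of $\OO$ whose differentials
are $\delta$-close to the horizontal lift. Radial parallel transport produces
such sections. Let $\chi_j$ be a subordinate partition of unity. For almost
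every $O\in O(n)$ we apply the first case to $w\circ(\sigma_jO)$ and
$\chi_j\,\tau\circ(\sigma_jO)$, computing in the frame $\sigma_jO$. Compared
with the quantities on $\OO$, the vector $U$ is unchanged, $W$ changes by at
most $c\delta|Dw|$ because of~\eqref{eq:lipZ}, and the gradient of $\tau$
changes by at most $c\delta|D\tau|$.

Now integrate over $O$ and sum over $j$. On the left Fatou's lemma applies,
since $u$ is locally Lipschitz in time with values in $L^2$, and $d\in L^2$.
On the right the terms with $\nabla\chi_j$ cancel. We
obtain~\eqref{eq:variation} up to an error
$c\delta\int\phi'(|U|)(\tau|Dw|+d|D\tau|)$, and we let $\delta\to0$.
\end{proof}

For a constant map $w=y$ we have $W=0$. So for almost every $t$ and every
Lipschitz function $\tau\geq0$ with compact support in $\Omega$,
\begin{equation}\label{eq:cacc}
  \int\tfrac12\tau\,\partial_td^2(u,y)+\int\tau\,\phi'(|\nabla u|)|\nabla u|
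  \leq\int d(u,y)\,\phi'(|\nabla u|)\,|\nabla\tau|.
\end{equation}

\section{Differentiability}

The aim of this section is the weighted energy estimate of
Theorem~\ref{thm:energy}. Here $u$ is either $\phi$-harmonic, or
$\phi$-caloric with a \emph{Lipschitz} initial value. We fix $T>0$ and put
\[
  v:=|\nabla u|,\qquad a(s):=\phi'(s)/s,\qquad V(s):=\sqrt{s\phi'(s)}.
\]
Local statements refer to the sets $(0,T)\times\pr^{-1}(\Omega')$ with
$\Omega'\Subset\Omega$. By~\eqref{eq:evi}, $\phi(v)$ is locally integrable in
this sense. The letter $C$ and the symbol $O(\cdot)$ may depend on everything
except the step size $h$.

Assumption~\ref{ass:phi} gives $\phi(2s)\lesssim\phi(s)$,
$V(s)^2\eqsim\phi(s)\eqsim s^2\phi''(s)$, $|a'(s)|\lesssim a(s)/s$ and
\begin{equation}\label{eq:V}
  V(s)-V(r)\gtrsim(1-r/s)\,V(s)\qquad\text{for }0\leq r<s.
\end{equation}
By~\cite{DE}, see also~\cite[Lemma~3.1]{DSS}, for $P,Q\in\R^{n+1}$ we have
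\begin{equation}\label{eq:hammer}
\begin{aligned}
  (A(P)-A(Q))\cdot(P-Q)&\eqsim\phi''(|P|+|Q|)|P-Q|^2
  \gtrsim|V(|P|)-V(|Q|)|^2,\\
  |A(P)-A(Q)|&\lesssim\phi''(|P|+|Q|)|P-Q|.
\end{aligned}
\end{equation}

For small $h>0$ and $k=1,\dots,n$ define on the frame bundle
\begin{gather*}
  w^k:=u\circ\Phi^k_h,\qquad v^k_h:=v\circ\Phi^k_h,\qquad
  \bar v:=v+\sum_kv^k_h,\\
  \delta_k:=\frac{d(u,w^k)}h,\qquad q:=\Big(\sum_k\delta_k^2\Big)^{1/2}.
\end{gather*}
We have $\delta_k\leq\fint_0^hv^k_s\,ds$. As $h\to0$, it follows that
$\delta_k\to|\partial_{H_k}u|$, $q\to v$ and $v^k_h\to v$ in $L^\phi_\loc$. In
particular $\phi(\bar v+q)$ is locally equi-integrable.

Let $\tilde H^k$ be the pull-back of $H$ under $\Phi^k_h$. For the pair
$(u,w^k)$ we set
\[
  U^k:=U(H),\quad W^k:=W(\tilde H^k),\quad
  \hat U^k:=U(\tilde H^k),\quad\hat W^k:=W(H).
\]
Then $|U^k|=v$ and $|W^k|=v^k_h$. Since $u$ is a lift, these vectors only
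depend on the projections to $M$ of the directions involved. The projections
of $\tilde H^k_i$ and of $d\Phi^k_h(H_i)$ are values of Jacobi fields with
vanishing initial derivative. In the parallel frame both are equal to
\begin{equation}\label{eq:jacobi}
  e_i-\tfrac12h^2\Rm(e_i,e_k)e_k+O(h^3),
\end{equation}
where $\Rm$ is the curvature tensor. Let
$\mathcal R_k:=\sum_i\pi(e_i,\Rm(e_i,e_k)e_k)$. Then
$\sum_k\mathcal R_k=\langle\Ric,\pi\rangle\geq-Kv^2$, and~\eqref{eq:lipZ} gives
\begin{equation}\label{eq:hat}
\begin{aligned}
  |\hat U^k-U^k|&\leq Ch^2v,&
  |\hat U^k|^2&=(1+O(h^3))|U^k|^2-h^2\mathcal R_k,\\
  |\hat W^k-W^k|&\leq Ch^2v^k_h,&
  |\hat W^k|^2&=(1+O(h^3))|W^k|^2-h^2\mathcal R_k\circ\Phi^k_h.
\end{aligned}
\end{equation}

We shall work with the quantities
\begin{align*}
  \EE_h&:=\frac1{h^2}\sum_k\big(A(W^k)-A(U^k)\big)\cdot(W^k-U^k),\\
  \Xi_h&:=\frac1h\sum_k\delta_k\big(A(W^k)-A(U^k)\big)',\qquad
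  G_h:=\frac1h\sum_k\delta_k(W^k-U^k)',\\
  \Gamma_h&:=\frac1{h^2}\sum_k|V(v^k_h)-V(v)|^2,\qquad
  \tilde\Gamma_h:=\fint_0^h\frac{s^2}{h^2}\,\Gamma_s\,ds.
\end{align*}
By~\eqref{eq:dd} we have $h\nabla\delta_k=(\hat W^k-U^k)'$. Hence
\begin{equation}\label{eq:gradq}
  q\nabla q=G_h+O(hq\bar v),\qquad
  |\nabla q|\leq\frac1h\sum_k|W^k-U^k|+Ch\bar v.
\end{equation}
Moreover,
\begin{equation}\label{eq:flux}
  \Gamma_h\lesssim\EE_h,\qquad
  |\Xi_h|\lesssim\EE_h^{1/2}\phi(\bar v)^{1/2}+h\tilde\Gamma_h.
\end{equation}
The first inequality is~\eqref{eq:hammer}. For the second we use
$\delta_k\leq\fint_0^hv^k_s\,ds$, as in~\cite{DE}, and estimate
$|A(W^k)-A(U^k)|\,v^k_s$. If $v^k_s\leq2(v+v^k_h)$, then
by~\eqref{eq:hammer} it is at most $ch\,\EE_h^{1/2}\phi(\bar v)^{1/2}$.
Otherwise it is at most $c\,\phi(v^k_s)\lesssim|V(v^k_s)-V(v)|^2$
by~\eqref{eq:V}.

A \emph{weight} is a non-decreasing function $f\in C^1([0,\infty))$ with
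$f\geq0$ such that $f'$ has compact support in $(0,\infty)$. We put
$F(s):=\int_0^srf(r)\,dr$. A \emph{cut-off} is a Lipschitz function
$\eta\colon[0,T]\times\Omega\to[0,1]$ that vanishes for $x$ outside a compact
subset of $\Omega$. Double integrals extend over the times $0<t<T$.

\begin{lemma}\label{lem:discrete}
Let $f$ be a weight, $\eta$ a cut-off and $\tau=f(q)\eta^2$. For small $h$,
\begin{equation}\label{eq:discrete}
  \Big[\int F(q)\eta^2\Big]_{t=0}^{t=T}
  +\iint\big(\tau\EE_h+\Xi_h\cdot\nabla\tau\big)
  \leq\iint\big(F(q)|\partial_t\eta^2|+\tau r_h+\varrho_h\big),
\end{equation}
where
\begin{align*}
  r_h&=\frac1{h^2}\sum_k\Big(A(U^k)\cdot(\hat W^k-W^k)
  +A(W^k)\cdot(\hat U^k-U^k)\Big),\\
  \varrho_h&=-\frac1h\sum_k\delta_k\,A(W^k)\cdot\partial_{\tilde H^k-H}\tau.
\end{align*}
With $D^{\mathrm v}$ denoting the derivative along the fibres, we have
\begin{equation}\label{eq:errors}
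  |r_h|\leq C\phi(\bar v),\qquad
  |\varrho_h|\leq Cq\,\phi'(\bar v)
  \Big(f'(q)\big(|D^{\mathrm v}q|+h|\nabla q|\big)+h\Big).
\end{equation}
\end{lemma}

Both $r_h$ and $\varrho_h$ vanish if $M$ is flat.

\begin{proof}
Fix $k$ and $t$, and let $d=h\delta_k$. Since $qf'(q)$ is bounded and
$h|Dq|\leq C\bar v$, we have $d|D\tau|\in L^\phi$. We apply
Lemma~\ref{lem:variation} twice. The first time we use $w^k(t)$ and $\tau$. The
second time we use $u(t)\circ\Phi^k_{-h}$ and $\tau\circ\Phi^k_{-h}$, and
change variables by $\Phi^k_h$. The two right hand sides are
\[
  \int A(U^k)\cdot\big(\tau(\hat W^k-U^k)+d\,\nabla\tau\big),\qquad
  \int A(W^k)\cdot\big(\tau(\hat U^k-W^k)-d\,\partial_{\tilde H^k}\tau\big).
\]
By~\eqref{eq:quad}, the two time differences on the left add up to
$d^2(t)-d^2(t-s)$, with an error that is $O(s^2)$ in $L^1$. The curve
$t\mapsto d(t)$ is locally Lipschitz in $L^2$ for $t>0$, hence differentiable
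at almost every $t$. At such a time $\int\tau\,d\,\partial_td$ is at most the
sum of the two right hand sides.

Now divide by $h^2$, sum over $k$ and use
$f(q)\sum_k\delta_k\partial_t\delta_k=\partial_tF(q)$. Integration in time
gives~\eqref{eq:discrete}, because $q$ is continuous in $L^2$ up to $t=0$.

The bound for $r_h$ follows from~\eqref{eq:hat}. The field $\tilde H^k-H$ is
$O(h)$, and by~\eqref{eq:jacobi} its horizontal part is $O(h^2)$. Since
$D^{\mathrm v}\eta=0$, this gives the bound for $\varrho_h$.
\end{proof}

We first take $f=1$.

\begin{lemma}\label{lem:higher}
The functions $\EE_h$ and $\tilde\Gamma_h$ are locally bounded in $L^1$. We
have $\nabla V(v)\in L^2_\loc$, and $v\in L^2_\loc$ in the caloric case. As
$h\to0$,
\[
  \frac{V(v^k_h)-V(v)}h\to\partial_{H_k}V(v)\ \text{ in }L^2_\loc,
  \qquad W^k-U^k\to0\ \text{ locally in measure}.
\]
In particular $\Gamma_h\to|\nabla V(v)|^2$ in $L^1_\loc$.
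\end{lemma}

\begin{proof}
Use~\eqref{eq:discrete} with $f=1$, $\eta=\eta(x)$ and any final time up to
$T$. At $t=0$ the function $q$ is bounded uniformly in $h$.
By~\eqref{eq:flux}, \eqref{eq:errors} and Young's inequality,
\[
  \sup_{t\leq T}\int q^2\eta^2+\iint\EE_h\eta^2
  \leq C+Ch\iint_{\supp\eta}\tilde\Gamma_h.
\]
Trivially $\Gamma_h=O(h^{-2})$ in $L^1_\loc$, and so
$\tilde\Gamma_h=O(h^{-2})$. As $\eta$ is arbitrary and $\Gamma_h\lesssim\EE_h$,
the inequality improves both bounds to $O(h^{-1})$. A second application gives
$O(1)$ for the left hand side, for $\Gamma_h$ and for $\tilde\Gamma_h$.

The assertions on $v$ and $V(v)$ follow from Fatou's lemma and the usual
properties of difference quotients. Finally,
$\phi''(v+v^k_h)|W^k-U^k|^2\to0$ in $L^1_\loc$. This gives the convergence in
measure on $\{v>0\}$, while $|W^k-U^k|=v^k_h\to0$ on $\{v=0\}$.
\end{proof}

The next lemma recovers the Uhlenbeck structure. We write
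$\pi_{ik}=\pi(e_i,e_k)$.

\begin{lemma}\label{lem:angle}
For every $\Omega'\Subset\Omega$ there is a sequence $h\to0$ along which
$\delta_kW^k_i\to\pi_{ik}$ in measure on $(0,T)\times\pr^{-1}(\Omega')$, for
all $i,k\leq n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:higher} it suffices to prove this for $\delta_kU^k_i$. Write
$\theta^k_h$ for the component $U^k_k$ at step size $h$. Then
$|\theta^k_h|\leq|\partial_{H_k}u|=\sqrt{\pi_{kk}}$. We differentiate the
distance to the point $y=u(z)$ along the flow line through $z$.
Lemma~\ref{lem:calculus} gives, for almost every $(t,z)$,
\[
  d\big(u(\Phi^k_{-\varepsilon}z),u(z)\big)
  =\int_0^\varepsilon\theta^k_h(\Phi^k_{-h}z)\,dh.
\]
Let $\chi\geq0$ be continuous with compact support in $\Omega$ and $\chi=1$ on
$\Omega'$. Multiply by $\chi/\varepsilon$ and integrate. As $\varepsilon\to0$
the left hand side tends to $\iint\chi\sqrt{\pi_{kk}}$. On the right we change
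variables and use that $\chi\circ\Phi^k_h\to\chi$ uniformly. Thus
\[
  \fint_0^\varepsilon\sum_k\iint\chi\big(\sqrt{\pi_{kk}}-\theta^k_h\big)\,dh
  \to0.
\]
The integrands are non-negative. So there is a sequence $h\to0$ along which
$\theta^k_h\to\sqrt{\pi_{kk}}$ and $\delta_k\to\sqrt{\pi_{kk}}$ almost
everywhere, for all $k$.

Fix a point of convergence. If $\pi_{kk}=0$, then $\pi_{ik}=0$ and
$\delta_kU^k_i\to0$. Otherwise let $P\in\R^n$ be a cluster point of $(U^k)'$.
By Lemma~\ref{lem:calculus}, $P\cdot\xi\leq\sqrt{\pi(\xi,\xi)}$ for all $\xi$,
and equality holds at $\xi=e_k$. Differentiating in $\xi$ at this point gives
$P_i=\pi_{ik}/\sqrt{\pi_{kk}}$, which proves the claim.
\end{proof}

\begin{lemma}\label{lem:sign}
Let $f$ be a weight and $\eta$ a cut-off supported in $[0,T]\times\Omega'$.
Along the sequence of Lemma~\ref{lem:angle},
\[
  \liminf_{h\to0}\iint\eta^2f'(q)\,\Xi_h\cdot\nabla q\geq0.
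\]
\end{lemma}

\begin{proof}
By~\eqref{eq:gradq}, replacing $\nabla q$ by $G_h/q$ changes the integrand by
at most $C\bar v\sum_k|A(W^k)-A(U^k)|$. This is dominated by $C\phi(\bar v)$
and tends to zero in measure. So we consider
\[
  I_h:=\iint\eta^2\,\frac{f'(q)}q\,\Xi_h\cdot G_h.
\]

\emph{Step 1: a pointwise lower bound.} We claim that
\begin{equation}\label{eq:lower}
  \Xi_h\cdot G_h\geq-c\,q^2\,\Gamma_h.
\end{equation}
This is trivial where $\bar v=0$. Suppose that $v>0$ and
$v/2\leq v^k_h\leq2v$ for all $k$. Then
\begin{equation}\label{eq:split}
  \Xi_h=a(v)G_h+b_h,\qquad
  b_h:=\sum_k\frac{a(v^k_h)-a(v)}h\,\delta_k(W^k)'.
\end{equation}
Since $|a'(s)|\lesssim a(s)/s$ and $(V')^2\eqsim a$, we have
\begin{equation}\label{eq:b}
  |b_h|^2\lesssim a(v)\,q^2\,\Gamma_h,
\end{equation}
and~\eqref{eq:lower} follows from $\Xi_h\cdot G_h\geq-|b_h|^2/(4a(v))$. In the
remaining case either the largest $v^k_h$ exceeds $2v$, or $\bar v\lesssim v$
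and some $v^k_h$ is below $v/2$. Either way~\eqref{eq:V} gives
$\phi(\bar v)\lesssim h^2\Gamma_h$. Hence
$|\Xi_h||G_h|\lesssim q^2h^{-2}\phi(\bar v)\lesssim q^2\Gamma_h$.

Let $S_h$ be the set where $v>0$ and where $q$ and all $v^k_h$ lie in
$[v/2,2v]$. Since $\supp f'$ is compact in $(0,\infty)$, the measure of
$\{\eta f'(q)\neq0\}\setminus S_h$ tends to zero. As $\Gamma_h$ is
equi-integrable, \eqref{eq:lower} and~\eqref{eq:split} give
\begin{equation}\label{eq:Ih}
  I_h\geq\iint\Big(|\zeta_hG_h|^2+\zeta_hG_h\cdot\frac{\zeta_hb_h}{a(v)}\Big)
  -o(1),\qquad
  \zeta_h:=\eta\,\chi_{S_h}\Big(\frac{f'(q)a(v)}q\Big)^{1/2}.
\end{equation}
The functions $\zeta_h$ are uniformly bounded and converge in measure to
$\zeta:=\eta\,(f'(v)a(v)/v)^{1/2}$, which is understood to be zero where $v=0$.

\emph{Step 2: the strong limit.} On $\{v>0\}$ put
$\nabla v:=\nabla V(v)/V'(v)$. By Lemmas~\ref{lem:higher} and~\ref{lem:angle},
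$\chi_{S_h}b_h\to a'(v)\,\pi\nabla v$ in measure on this set. By~\eqref{eq:b},
$|\zeta_hb_h/a(v)|^2\leq C\Gamma_h$. Vitali's theorem yields
\begin{equation}\label{eq:strong}
  \frac{\zeta_hb_h}{a(v)}\to\zeta\,\frac{a'(v)}{a(v)}\,\pi\nabla v
  \qquad\text{in }L^2.
\end{equation}

\emph{Step 3: the weak limit.} Choose $g\in C^1([0,\infty))$ with $g'(s)=s$ on
$\supp f'$ and with $\supp g'$ compact in $(0,\infty)$. Choose $v_*>0$ such
that $g'=0$ on $[0,4\sqrt n\,v_*]$. We show that $\nabla g(q)$ is locally
equi-integrable. By~\eqref{eq:gradq} it is enough to consider
$h^{-1}|W^k-U^k|$ on the set $\{q\geq4\sqrt n\,v_*\}$.

Where $v\geq v_*$, we have $1/\phi''(v+v^k_h)\leq C\bar v$. Hence
$h^{-1}|W^k-U^k|\leq C\EE_h^{1/2}\bar v^{1/2}$. This is equi-integrable,
because $\EE_h$ is bounded in $L^1$ and $\bar v$ is equi-integrable.

Where $v<v_*$, \eqref{eq:V} gives $(s-2v_*)_+\leq C|V(s)-V(v)|^2$ for all
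$s\geq0$. Some $\delta_l$ is at least $4v_*$, so
\[
  2v_*\leq\fint_0^h(v^l_s-2v_*)_+\,ds\leq Ch^2\tilde\Gamma_h,
  \qquad v^k_h\leq2v_*+Ch^2\Gamma_h.
\]
Therefore $h^{-1}|W^k-U^k|\leq\bar v/h\leq Ch(\Gamma_h+\tilde\Gamma_h)$, which
tends to zero in $L^1_\loc$.

Since $g(q)\to g(v)$, the Dunford--Pettis theorem gives
$\nabla g(q)\rightharpoonup\nabla g(v)$ in $L^1_\loc$. Such a convergence
survives multiplication by uniformly bounded functions that converge in
measure. With~\eqref{eq:gradq} we get
$\zeta_hG_h\rightharpoonup\zeta\,v\nabla v$ in $L^1$. On $S_h$ we have
$a(v)|G_h|^2\lesssim q^2\EE_h$. So $\zeta_hG_h$ is bounded in $L^2$ and
converges weakly in $L^2$ as well.

Combining this with~\eqref{eq:Ih} and~\eqref{eq:strong}, we find
\[
  \liminf_{h\to0}I_h\geq\iint\zeta^2\Big(v^2|\nabla v|^2
  +\frac{v\,a'(v)}{a(v)}\,\pi(\nabla v,\nabla v)\Big).
\]
The integrand is non-negative, because
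$0\leq\pi(\xi,\xi)\leq v^2|\xi|^2$ and
$sa'(s)/a(s)=s\phi''(s)/\phi'(s)-1>-1$.
\end{proof}

We arrive at the metric counterpart of the weighted energy estimate
of~\cite{DSS}.

\begin{theorem}\label{thm:energy}
Let $u$ be $\phi$-caloric with Lipschitz initial value. For every weight $f$
and every cut-off $\eta$,
\begin{multline*}
  \Big[\int F(v)\eta^2\Big]_{t=0}^{t=T}
  +\frac1c\iint|\nabla V(v)|^2f(v)\eta^2\\
  \leq\iint F(v)|\partial_t\eta^2|
  +c\iint\phi(v)f(v)\big(|\nabla\eta|^2+K\eta^2\big).
\end{multline*}
For $\phi$-harmonic maps the same holds without the terms containing $F$.
\end{theorem}

\begin{proof}
We pass to the limit in~\eqref{eq:discrete} along the sequence of
Lemma~\ref{lem:angle}. For the terms with $F$ we use Fatou's lemma at $t=T$,
bounded convergence at $t=0$, and $q\to v$ in $L^2_\loc$, which holds since
$v\in L^2_\loc$. By~\eqref{eq:flux} and Young's inequality,
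\[
  \tau\EE_h+\Xi_h\cdot\nabla\tau\geq\frac1c\,\tau\,\Gamma_h
  -c\,f(q)\phi(\bar v)|\nabla\eta|^2-Ch\,\eta\,\tilde\Gamma_h
  +\eta^2f'(q)\,\Xi_h\cdot\nabla q.
\]
Lemmas~\ref{lem:higher} and~\ref{lem:sign} take care of all these terms.

It remains to treat $r_h$ and $\varrho_h$. As $A(W^k)-A(U^k)\to0$ in measure,
exchanging $A(U^k)$ and $A(W^k)$ in $r_h$ does not affect its limit in measure.
We then use~\eqref{eq:hat} and the identity
$2P\cdot(\hat P-P)=|\hat P|^2-|P|^2-|\hat P-P|^2$. This gives
\[
  r_h\to-a(v)\sum_k\mathcal R_k\leq Kv\phi'(v)
\]
in measure, where the limit is zero on $\{v=0\}$. By~\eqref{eq:errors} the
convergence also holds in $L^1_\loc$.

Let $\xi$ be the vertical field generated by a skew-symmetric matrix $(o_{il})$.
The projection of $d\Phi^l_h(\xi)$ to $M$ is $h\sum_io_{il}e_i+O(h^2)$ in the
parallel frame. So~\eqref{eq:dd} gives
$\partial_\xi\delta_l=\sum_io_{il}W^l_i+O(h\bar v)$. Hence
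$|D^{\mathrm v}q|\leq C\bar v$, and by Lemma~\ref{lem:angle}
\[
  q\,\partial_\xi q\to\sum_{i,l}o_{il}\,\pi_{il}=0\qquad\text{in measure}.
\]
By~\eqref{eq:gradq} and Lemma~\ref{lem:higher}, also $h|\nabla q|\leq C\bar v$
and $h|\nabla q|\to0$ in measure. Now~\eqref{eq:errors} shows that
$|\varrho_h|\leq C\phi(\bar v+q)$ and that $\varrho_h\to0$ in measure, hence in
$L^1$.
\end{proof}

Let $f$ increase to the indicator function of $(\gamma,\infty)$, and vary the
final time. This gives the following estimate on level sets.

\begin{corollary}\label{cor:level}
Let $\gamma>0$ and $V_\gamma:=(V(v)-V(\gamma))_+$. If $|\nabla u_0|\leq\gamma$
wherever $\eta(0,\cdot)\ne0$, then
\begin{multline*}
  \sup_{0<t<T}\int(v^2-\gamma^2)_+\,\eta^2+\iint|\nabla(V_\gamma\eta)|^2\\
  \lesssim\iint_{\{v>\gamma\}}\Big(\phi(v)\big(|\nabla\eta|^2+K\eta^2\big)
  +v^2|\partial_t\eta|\Big).
\end{multline*}
For $\phi$-harmonic maps and $\eta=\eta(x)$ this holds for all $\gamma>0$,
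without the supremum term.
\end{corollary}

\section{$L^\infty$-bounds of the gradient}\label{sec:bounds}

We now apply the De Giorgi scheme of~\cite{DSS}. All balls $B_r$ in this
section satisfy $Kr^2\leq16$. We use the Bishop--Gromov volume comparison and
the Sobolev inequality of Saloff-Coste~\cite{Sal}: with $\nu=\max\{n,3\}$,
\begin{equation}\label{eq:sobolev}
  \Big(\fint_{B_r}|g|^{\frac{2\nu}{\nu-2}}\Big)^{\frac{\nu-2}\nu}
  \lesssim\fint_{B_r}\big(r^2|\nabla g|^2+g^2\big)
  \qquad\text{for }g\in W^{1,2}_0(B_r).
\end{equation}
We also use the following fact, see~\cite[Lemma~7.1]{Giu}. If
$0\le Y_{j+1}\leq c\,64^j\,Y_j(Y_j/\mu)^{2/\nu}$ and $Y_0\leq\varepsilon\mu$
with a sufficiently small $\varepsilon=\varepsilon(c,\nu)$, then $Y_j\to0$. The
levels are $\gamma_j:=\gamma(1-2^{-j-1})$. By~\eqref{eq:V},
\begin{equation}\label{eq:levels}
  \phi(v)\lesssim4^jV_{\gamma_j}^2,\qquad
  \gamma^2\lesssim2^j(v^2-\gamma_j^2)\qquad\text{on }\{v>\gamma_{j+1}\}.
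\end{equation}

For a cylinder $Q=(t_0-\alpha r^2,t_0)\times B_r$ we denote by $\sigma Q$ the
cylinder with $\sigma r$ in place of $r$. Part (b) of the next lemma uses the
intrinsic cylinders of DiBenedetto and Friedman~\cite{DF}.

\begin{lemma}\label{lem:degiorgi}
Let $u$ be $\phi$-caloric with Lipschitz initial value.
\begin{enumerate}
\item[(a)] The function $v$ is bounded on $(0,T)\times\Omega'$ for all $T>0$
and $\Omega'\Subset\Omega$.
\item[(b)] There is $\varepsilon=\varepsilon(n,\Lambda)>0$ with the following
property. Let $\lambda>0$ and $\alpha=\lambda^2/\phi(\lambda)$, and let $Q$ be
a cylinder with $t_0\geq\alpha r^2$ and $B_r\Subset\Omega$. If $v\leq\lambda$
on $Q$ and $\fint_Q\phi(v)\leq\varepsilon\phi(\lambda)$, then
$v\leq\lambda/2$ on $\frac12Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_j=\frac12(1+2^{-j})Q$ and $E_j=Q_j\cap\{v>\gamma_j\}$, and put
\[
  Y_j:=\frac1{|Q|}\iint_{E_j}\phi(v),\qquad
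  Z_j:=\frac1{\alpha|Q|}\iint_{E_j}v^2.
\]
On $[0,t_0]\times\Omega$ take cut-offs with $\eta_j=1$ on $Q_{j+1}$,
$\eta_j=0$ outside $\overline{Q_j}$, $|\nabla\eta_j|\lesssim2^j/r$ and
$|\partial_t\eta_j|\lesssim2^j/(\alpha r^2)$. The right hand side in
Corollary~\ref{cor:level} is then at most $c\,4^j\alpha|B_r|(Y_j+Z_j)$. Let
$E_j(t)$ denote the time slices of $E_j$. By~\eqref{eq:levels}
and~\eqref{eq:sobolev},
\begin{align*}
  \sup_t\frac{|E_{j+1}(t)|}{|B_r|}
  &\lesssim8^j\,\frac{\alpha}{\gamma^2}\,(Y_j+Z_j),\\
  \fint_{t_0-\alpha r^2}^{t_0}\Big(\fint_{B_r}
  (V_{\gamma_j}\eta_j)^{\frac{2\nu}{\nu-2}}\Big)^{\frac{\nu-2}\nu}dt
  &\lesssim4^j(Y_j+Z_j).
\end{align*}
H\"older's inequality on each slice and~\eqref{eq:levels} give
\begin{equation}\label{eq:recursion}
  Y_{j+1}\lesssim64^j(Y_j+Z_j)
  \Big(\frac{\alpha\,(Y_j+Z_j)}{\gamma^2}\Big)^{2/\nu}.
\end{equation}

For (b) take $\gamma=\lambda/2$. On $E_j$ we have
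$\lambda/4\leq v\leq\lambda$, so $Z_j\lesssim Y_j$. Thus
$Y_{j+1}\lesssim64^jY_j(Y_j/\phi(\lambda))^{2/\nu}$, and $Y_j\to0$ if
$\varepsilon$ is small.

For (a) take $t_0=\alpha r^2=T$ and $\gamma\geq2\sup|\nabla u_0|$. This time we
shrink only the balls, keep the time interval $(0,T)$, and use cut-offs that do
not depend on time. Corollary~\ref{cor:level} still applies,
and~\eqref{eq:recursion} holds without $Z_j$. For large $\gamma$ we get
$Y_j\to0$, that is, $v\leq\gamma$ on $(0,T)\times B_{r/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Assume first that $u_0$ is Lipschitz. For $1\leq s\leq\frac32$ let
\[
  P_s:=\big((1-\tfrac s2)t,\,t\big)\times sB,\qquad\lambda(s):=\sup_{P_s}v.
\]
By Lemma~\ref{lem:degiorgi}(a) these numbers are bounded. Fix $s<s'$, put
$\sigma=s'-s$ and $\lambda=\lambda(s')$, and assume $\lambda>0$. Let
\[
  \alpha:=\frac{\lambda^2}{\phi(\lambda)},\qquad
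  r:=\min\Big\{\sigma R,\Big(\frac{\sigma t}{2\alpha}\Big)^{1/2}\Big\}.
\]
Every cylinder $Q=(t_0-\alpha r^2,t_0)\times B_r(x_0)$ with $(t_0,x_0)\in P_s$
lies in $P_{s'}$, and the cylinders $\frac14Q$ cover $P_s$. We apply
Lemma~\ref{lem:degiorgi}(b) to $\frac12Q$. It follows that either
$\lambda(s)\leq\lambda/2$, or one of these cylinders satisfies
\begin{equation}\label{eq:large}
  \phi(\lambda)\lesssim\fint_{\frac12Q}\phi(v).
\end{equation}

(a) Let $y$ be the center of the ball that contains the data. The nearest
point projection onto this ball is $1$-Lipschitz and fixes the data. By
uniqueness of the minimizers in the construction of the flow, $d(u,y)\leq L$ at
all times. We use~\eqref{eq:cacc} with a cut-off between $\frac12Q$ and $Q$ and
obtain
\[
  \fint_{\frac12Q}\phi(v)\lesssim\frac{L\phi'(\lambda)}r+\frac{L^2}{\alpha r^2}
  \lesssim\phi(\lambda)\Big(\frac L{\lambda r}+\frac{L^2}{\lambda^2r^2}\Big).
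\]
So~\eqref{eq:large} implies $\lambda r\lesssim L$. By the choice of $r$ this
means $\lambda\lesssim L/(\sigma R)$ or $\phi(\lambda)\lesssim L^2/(\sigma t)$.
In all cases
\[
  \phi(\lambda(s))\leq\tfrac12\phi(\lambda(s'))
  +\frac c{(s'-s)^{\Lambda+1}}\Big(\phi\Big(\frac LR\Big)+\frac{L^2}t\Big).
\]
The iteration lemma~\cite[Lemma~6.1]{Giu} removes the first term on the right
and gives the estimate in (a) for $\lambda(1)$.

(b) Let $\rho(\lambda)$ denote the left hand side of the estimate in (b), and
let $\kappa=\min\{p,\,p+\frac n2(p-2)\}>0$. Then $\rho(\lambda)/\lambda^\kappa$
is non-decreasing. If~\eqref{eq:large} holds, volume comparison gives
\[
  \phi(\lambda)\lesssim\Big(\frac Rr\Big)^n\frac{E(u(t/4))}{|B|}.
\]
Since $(r/R)^2\geq\sigma^2\min\{1,t/(\alpha R^2)\}$, we have in all cases
\[
  \rho(\lambda(s))\leq2^{-\kappa}\rho(\lambda(s'))
  +\frac c{(s'-s)^n}\,\frac{E(u(t/4))}{|B|}.
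\]
We iterate as before. By~\eqref{eq:evi},
$E(u(t/4))\leq E(w)+2d_2^2(u_0,w)/t$ for $w\in\KK$. This gives the estimate in
(b) for $\lambda(1)$.

A general $u_0$ is the $L^2$-limit of Lipschitz maps, which in case (a) can be
taken with values in the same ball, see Remark~\ref{rem:convex}. The
corresponding flows converge to $u$ in $L^2$ at each time. Local Lipschitz
bounds pass to $L^2$-limits, and $|\nabla u|$ is at most $\sqrt n$ times the
local Lipschitz constant. Since $u$ is continuous in $L^2$, the estimates hold
on $B$ at every time in $[t/2,t]$.

It remains to prove the continuity in time. We work in a region where
$v\leq\lambda$, with the representative that is continuous in space. Let
$t_1<t_2$, $r=\sqrt{t_2-t_1}$, $y=u(t_1,x)$ and
$\mu=\sup_{t_1\leq t\leq t_2}d(u(t,x),y)$, the supremum being taken over all
times. This number is finite, since $u(t)$ is bounded in $L^2$. On
$[t_1,t_2]\times B_r(x)$ we have $d(u,y)\leq\mu+\lambda r$.
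Integrating~\eqref{eq:cacc} in time, with a cut-off between $B_{r/2}(x)$ and
$B_r(x)$, gives
\[
  (\mu-\lambda r)_+^2\lesssim\lambda^2r^2+r\,\phi'(\lambda)(\mu+\lambda r).
\]
Hence $\mu\lesssim(\lambda+\phi'(\lambda))\sqrt{t_2-t_1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harmonic}]
Let $B^j=(1+2^{-j})B$, $E_j=B^j\cap\{v>\gamma_j\}$ and
$Y_j=|2B|^{-1}\int_{E_j}\phi(v)$. Then
$|E_{j+1}|/|2B|\lesssim Y_j/\phi(\gamma)$. We use Corollary~\ref{cor:level}
with a cut-off between $B^{j+1}$ and $B^j$. Together with~\eqref{eq:levels},
\eqref{eq:sobolev} and H\"older's inequality it gives
\[
  Y_{j+1}\lesssim16^j\,Y_j\,\big(Y_j/\phi(\gamma)\big)^{2/\nu}.
\]
So $v\leq\gamma$ on $B$ as soon as $\phi(\gamma)>c\fint_{2B}\phi(v)$. This is
the first inequality, and it shows that $u$ is locally Lipschitz.

For the second, use~\eqref{eq:cacc} with $\tau=\eta^{\Lambda+1}$, where $\eta$
is a cut-off between $2B$ and $4B$. Let $s=d(u,y)/R$. The integrand on the
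right is at most $c_1\eta^\Lambda s\,\phi'(v)$. Where $\eta v\geq2c_1s$, it is
absorbed by the left hand side. Elsewhere it is at most
$c_1\eta^\Lambda s\,\phi'(2c_1s/\eta)\lesssim\phi(s)$, because
$\phi'(r)/r^\Lambda$ is non-increasing. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amb} L.~Ambrosio, \emph{Metric space valued functions of bounded
variation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{17} (1990),
439--478.

\bibitem{Bac} M.~Ba\v c\'ak, \emph{Convex analysis and optimization in Hadamard
spaces}, De Gruyter, Berlin, 2014.

\bibitem{Che} S.-Y.~Cheng, \emph{Liouville theorem for harmonic maps}, Proc.
Sympos. Pure Math. \textbf{36} (1980), 147--151.

\bibitem{DiB} E.~DiBenedetto, \emph{Degenerate parabolic equations}, Springer,
New York, 1993.

\bibitem{DF} E.~DiBenedetto and A.~Friedman, \emph{H\"older estimates for
nonlinear degenerate parabolic systems}, J. Reine Angew. Math. \textbf{357}
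(1985), 1--22.

\bibitem{DE} L.~Diening and F.~Ettwein, \emph{Fractional estimates for
non-differentiable elliptic systems with general growth}, Forum Math.
\textbf{20} (2008), 523--556.

\bibitem{DSS} L.~Diening, T.~Scharle and S.~Schwarzacher, \emph{Regularity for
parabolic systems of Uhlenbeck type with Orlicz growth}, J. Math. Anal. Appl.
\textbf{472} (2019), 46--60.

\bibitem{FR} A.~Fardoun and R.~Regbaoui, \emph{Heat flow for $p$-harmonic maps
between compact Riemannian manifolds}, Indiana Univ. Math. J. \textbf{51}
(2002), 1305--1320.

\bibitem{Fre} B.~Freidin, \emph{A Bochner formula for harmonic maps into
non-positively curved metric spaces}, Calc. Var. Partial Differential
Equations \textbf{58} (2019).

\bibitem{Gig} N.~Gigli, \emph{On the regularity of harmonic maps from
RCD$(K,N)$ to CAT$(0)$ spaces and related results}, Ars Inven. Anal. (2023).

\bibitem{Giu} E.~Giusti, \emph{Direct methods in the calculus of variations},
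World Scientific, 2003.

\bibitem{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces
and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math.
IH\'ES \textbf{76} (1992), 165--246.

\bibitem{GX} C.-Y.~Guo and C.-L.~Xiang, \emph{Regularity of quasi-$n$-harmonic
mappings into NPC spaces}, Ann. Mat. Pura Appl. \textbf{198} (2019), 367--380.

\bibitem{HL} R.~Hardt and F.-H.~Lin, \emph{Mappings minimizing the $L^p$ norm
of the gradient}, Comm. Pure Appl. Math. \textbf{40} (1987), 555--588.

\bibitem{Jos} J.~Jost, \emph{Nonlinear Dirichlet forms}, in: New directions in
Dirichlet forms, Amer. Math. Soc., Providence, 1998, 1--47.

\bibitem{KS} N.~Korevaar and R.~Schoen, \emph{Sobolev spaces and harmonic maps
for metric space targets}, Comm. Anal. Geom. \textbf{1} (1993), 561--659.

\bibitem{LSSW} F.-H.~Lin, A.~Segatti, Y.~Sire and C.~Wang, \emph{Heat flow of
harmonic maps into CAT$(0)$-spaces}, preprint, 2026.

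\bibitem{May} U.~F.~Mayer, \emph{Gradient flows on nonpositively curved metric
spaces and harmonic maps}, Comm. Anal. Geom. \textbf{6} (1998), 199--253.

\bibitem{MS} A.~Mondino and D.~Semola, \emph{Lipschitz continuity and
Bochner--Eells--Sampson inequality for harmonic maps from RCD$(K,N)$ spaces to
CAT$(0)$ spaces}, preprint, 2022.

\bibitem{Res68} Yu.~G.~Reshetnyak, \emph{Inextensible mappings in a space of
curvature no greater than $K$}, Siberian Math. J. \textbf{9} (1968), 683--689.

\bibitem{Res97} Yu.~G.~Reshetnyak, \emph{Sobolev-type classes of functions with
values in a metric space}, Siberian Math. J. \textbf{38} (1997), 567--583.

\bibitem{Sal} L.~Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian
manifolds}, J. Differential Geom. \textbf{36} (1992), 417--450.

\bibitem{Uhl} K.~Uhlenbeck, \emph{Regularity for a class of non-linear elliptic
systems}, Acta Math. \textbf{138} (1977), 219--240.

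\bibitem{ZZZ} H.-C.~Zhang, X.~Zhong and X.-P.~Zhu, \emph{Quantitative gradient
estimates for harmonic maps into singular spaces}, Sci. China Math.
\textbf{62} (2019), 2371--2400.

\bibitem{ZZ18} H.-C.~Zhang and X.-P.~Zhu, \emph{Lipschitz continuity of
harmonic maps between Alexandrov spaces}, Invent. Math. \textbf{211} (2018),
863--934.

\bibitem{ZZ26} H.-C.~Zhang and X.-P.~Zhu, \emph{Lipschitz regularity of
harmonic map heat flows into CAT$(0)$ spaces}, preprint, 2026.

\end{thebibliography}

\end{document}
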